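\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\U}{\mathbb U}
\newcommand{\PP}{\mathbb P}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ic}{\mathcal I}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\nn}{\mathfrak n}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{theoD}{Theorem D}
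\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Weakly hyperbolic and linear groups on the Random Graph]{Homogeneous actions of weakly hyperbolic and linear groups on the Random Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable group which either has an action of general type on a hyperbolic space that is faithful on the limit set, or is linear in characteristic zero. We prove that $\Gamma$ acts faithfully and homogeneously on the Random Graph if and only if it satisfies no mixed identity. In that case it has such an action on every bounded countable Urysohn space, and in particular it is highly transitive. This applies to acylindrically hyperbolic groups with trivial finite radical, to ${\rm BS}(2,3)$ and to $\PSL_n(\Z)$ for all $n\geq2$.
\end{abstract}
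\maketitle

\section*{Introduction}

\noindent Up to isomorphism there is one countable graph $\Rc$ in which, for all disjoint finite sets of vertices $U,V$, the set $\Rc_{U,V}$ of the other vertices joined to all of $U$ and to none of $V$ is infinite. This is the \emph{Random Graph}. An action $\Gamma\curvearrowright\Rc$ is \emph{homogeneous} when each isomorphism between finite induced subgraphs is the restriction of an element of $\Gamma$. Following Fima, Moon and Stalder \cite{FMS21}, let $\Hc_\Rc$ be the class of countable groups with a faithful homogeneous action on $\Rc$. These are the countable dense subgroups of $\Aut(\Rc)$. Replacing $\Rc$ by the Urysohn space $\U_S$ of a bounded distance set $S$ gives a class $\Hc_S$. Here $\Hc_{\{0,1,2\}}=\Hc_\Rc$, and $\Hc_{\{0,1\}}$ is the class of \emph{highly transitive} groups.

The first known members of $\Hc_\Rc$ were free groups \cite{Mac86} and a locally finite group \cite{BM05}. Free products with an infinite factor were added in \cite{FMS21}, together with amalgams and HNN extensions over finite highly core-free subgroups. Fima, Le Ma\^itre, Melleray and Moon \cite{FLMM22} allowed infinite highly core-free edge groups and all bounded $S$.

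More is known about high transitivity. It holds for acylindrically hyperbolic groups with trivial finite radical \cite{HO16}, for unbounded center-free subgroups of ${\rm SL}_2$ over a local field that are not virtually solvable \cite{GGS22}, and for groups with a minimal action of general type on a tree that is topologically free on the boundary \cite{FLMS22}. The last paper leaves open the extension of its result to bounded Urysohn spaces.

A group in $\Hc_\Rc$ must be \emph{mixed identity free}, or MIF (Section 1.2). We prove that this is the only obstruction in two large classes of groups. In the first one, neither the space nor the action is assumed to be proper, and no acylindricity is required.

\begin{theoA}
Let a countable group $\Gamma$ have an action of general type on a geodesic hyperbolic space, and assume that the action on the limit set $\Lambda$ is faithful. The following are equivalent.
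\begin{enumerate}
\item $\Gamma\in\Hc_\Rc$.
\item $\Gamma\in\Hc_S$ for every bounded distance set $S$.
\item $\Gamma$ is highly transitive.
\item $\Gamma$ is MIF.
\item $\Gamma\curvearrowright\Lambda$ is topologically free.
\end{enumerate}
\end{theoA}

\noindent The implications $(3)\Rightarrow(4)\Leftrightarrow(5)$ are due to Rybak \cite{Ry26}. What we add is that $(5)$ implies $(1)$, $(2)$ and $(3)$. The second class includes lattices of higher rank.

\begin{theoB}
Let $\Gamma$ be a countable group which is linear over a field of characteristic zero. Then conditions $(1)$--$(4)$ of Theorem A are equivalent.
\end{theoB}

\begin{corC}
The following countable groups belong to $\Hc_\Rc$, and to $\Hc_S$ for all bounded $S$.
\begin{enumerate}
\item Acylindrically hyperbolic groups without non-trivial finite normal subgroup. These include all free products of two non-trivial groups except $\Z/2*\Z/2$.
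\item Groups with a minimal action of general type on a tree that is topologically free on the boundary. These include the non-solvable icc Baumslag--Solitar groups.
\item Zariski dense subgroups of $\PGL_n(\C)$ for $n\geq2$, such as $\PSL_n(\Z)$ and $\PGL_n(\Q)$.
\end{enumerate}
\end{corC}

\noindent Item $(2)$ is the extension left open in \cite{FLMS22}. To our knowledge, even the high transitivity of $\PSL_n(\Z)$ is new for $n\geq3$.

Both theorems come from one criterion. A \emph{ping-pong ideal} is a notion of smallness for subsets of $\Gamma$ under which every small set has a ping-pong partner, and the set of words formed with this partner is small again (Definition \ref{DefIdeal}).

\begin{theoD}
A countable group with a ping-pong ideal belongs to $\Hc_S$ for every bounded $S$.
\end{theoD}

\noindent Theorem D is proved by building an invariant pseudo-metric on $\Gamma$ in stages. When $S=\{0,1\}$, this is the method of enlarging a point stabilizer used by Hickin \cite{Hi92}, Chaynikov \cite{Ch12} and Hull--Osin \cite{HO16}. Without acylindricity we have no control over arbitrary double cosets of the stabilizer. We therefore keep track only of the elements of non-maximal length, and we never multiply two small sets. Nowhere dense limit sets serve as a notion of smallness in \cite{GGS22}. Ours is measured by Hausdorff dimension, as in the construction by Dey and Hurtado of discrete groups with full limit set \cite{DH24}.

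Projective ping-pong is due to Tits \cite{Ti72}, and the use of limits of minimal rank is classical, see \cite{AMS95}. The link between mixed identities and highest weight coefficients goes back to Tomanov \cite{To85}; see also \cite{JTT25} for ping-pong with finite subgroups. The sets $O(\gamma)$ of Section 5 are the opposition diagrams classified by Parkinson and Van Maldeghem \cite{PVM19}. We reprove the part of that classification which we need.

Section 1 fixes the terminology. Theorem D is proved in Section 2 and Theorem A in Section 3. Sections 4 and 5 contain the dynamical and the algebraic ingredients of Theorem B, which is proved in Section 6 along with Corollary C.

\section{Preliminaries}

\subsection{Urysohn spaces}
A \emph{bounded distance set} is a countable set $S\subset[0,M]$, with $M>0$, which contains $0$ and $M$ and is stable under $(a,b)\mapsto\min(a+b,M)$. The space $\U_S$ is the unique countable metric space with distances in $S$ that has the following \emph{extension property}: if $A$ is a finite subset and $f:A\to S$ satisfies
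\begin{equation}\label{EqKatetov}
|f(a)-f(a')|\leq d(a,a')\leq f(a)+f(a')\qquad(a,a'\in A),
\end{equation}
then $f=d(z,\cdot)|_A$ for some point $z$; see \cite[Section 2]{FLMM22}. An isometric action on $\U_S$ is homogeneous if it realizes all finite partial isometries. The space $\U_{\{0,1,2\}}$ is $\Rc$ with its graph metric.

\subsection{Words with constants}
For $w\in\Gamma*\langle t\rangle$ and $g\in\Gamma$, let $w(g)\in\Gamma$ be the value of $w$ at $t=g$. The group $\Gamma$ is \emph{MIF} if no $w\neq1$ has $w(g)=1$ for all $g$.

A triple $(\e,h,\e')$, with $\e,\e'=\pm1$ and $h\in\Gamma$, is \emph{reduced} unless $h=1$ and $\e'=-\e$. For $D\subset\Gamma$, a \emph{$D$-word} is an expression
\begin{equation}\label{EqWord}
w=h_0t^{\e_1}h_1\cdots t^{\e_n}h_n,\qquad n\geq1,\quad h_i\in D,
\end{equation}
in which $(\e_i,h_i,\e_{i+1})$ is reduced for $0<i<n$. We write $W(D,g)$ for the set of values of the $D$-words at $g$. It is symmetric if $D$ is.

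\begin{remark}\label{RmkDiagonal}
By a diagonal argument, any sequence of pairwise distinct $D$-words has a subsequence $(w_m)$ of one of two types.
\begin{itemize}
\item[(I)] All $w_m$ start with the same string $p=h_0t^{\e_1}\cdots h_{i-1}t^{\e_i}$, possibly empty, and the coefficients $h^{(m)}$ which come next are pairwise distinct.
\item[(II)] There is an infinite string $h_0t^{\e_1}h_1t^{\e_2}\cdots$ each of whose prefixes is a prefix of $w_m$ for all large $m$.
\end{itemize}
\end{remark}

\noindent The next fact is known, see \cite{EGLM21}.

\begin{proposition}\label{PropMIF}
Every $\Gamma\in\Hc_\Rc$ is MIF.
\end{proposition}

\begin{proof}
If $\gamma x\neq x$, then $\gamma$ moves every vertex of $\Rc_{\{x\},\{\gamma x\}}$. Hence any $\gamma\neq1$ moves infinitely many vertices. Taking $x,\gamma x\notin U\cup V$, we see that it moves infinitely many vertices of each $\Rc_{U,V}$.

Given a $\Gamma$-word \eqref{EqWord} and a vertex $x_0$, we build a finite partial isomorphism $\psi$ while applying $w(\psi)$ to $x_0$ letter by letter. Suppose that we reach $t^{\e_i}$ at a vertex $x$ outside the domain of $\psi^{\e_i}$. We may put $\psi^{\e_i}(x)=z$ for any $z$ in some set $\Rc_{U,V}$. Choose $z$ such that $z$ and $h_{i-1}z$ have not been met before, and are distinct if $h_{i-1}\neq1$. Since the word is reduced, the process can continue. It ends at a vertex other than $x_0$, so $w(g)\neq1$ for any $g\in\Gamma$ extending $\psi$.
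\end{proof}

\noindent We also use the dichotomy of Hull and Osin \cite[Theorem 5.9]{HO16}: \emph{a highly transitive countable group is MIF or has a normal subgroup isomorphic to the finitary alternating group ${\rm Alt}(\mathbb N)$.}

Finally, a subset of a metric space is \emph{$s$-null} if its $s$-dimensional Hausdorff measure is zero. If $\sum_i({\rm diam}\,Y_i)^s<\infty$, then the points lying in infinitely many $Y_i$ form an $s$-null set.

\section{Homogeneous actions from ping-pong ideals}

\begin{definition}\label{DefIdeal}
A \emph{ping-pong ideal} of $\Gamma$ is a family $\Ic$ of subsets of $\Gamma$ such that:
\begin{enumerate}
\item $\Ic$ contains the finite sets, and is stable under subsets, finite unions, inversion, and left and right translations;
\item for every $D\in\Ic$ there is $g\in\Gamma$ with $1\notin W(D,g)$ and $W(D,g)\in\Ic$.
\end{enumerate}
\end{definition}

\noindent It is enough to check $(2)$ for symmetric sets $D$ containing $1$.

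Fix a countable group $\Gamma$ with a ping-pong ideal $\Ic$, and a bounded distance set $S$ with maximum $M$. A \emph{length} is a symmetric subadditive map $\ell:\Gamma\to S$ with $\ell(1)=0$. It defines a left-invariant pseudo-metric $d(x,y)=\ell(x^{-1}y)$. Call $\ell$ \emph{small} if it takes finitely many values and $\{\ell<M\}\in\Ic$.

For a finite set $A\subset\Gamma$, a map $\omega:A\times A\to S$ is \emph{compatible} with $\ell$ if, for all $a,a',b,b'\in A$,
\begin{gather}
\omega(a,b)\leq d(a,a')+\omega(a',b')+d(b',b),\label{EqC1}\\
|d(a,a')-d(b,b')|\leq\omega(a,b)+\omega(a',b').\label{EqC2}
\end{gather}

\begin{lemma}\label{LemGlue}
Let $\ell$ be a small length, let $\omega:A\times A\to S$ be compatible with $\ell$, and let $E\subset\Gamma$ be finite. There are a small length $\ell'$ and $g\in\Gamma$ such that $\ell'=\ell$ on $E$ and $\ell'(a^{-1}gb)=\omega(a,b)$ for all $a,b\in A$.
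\end{lemma}

\begin{proof}
Let $B=\{\ell<M\}$, and let $F$ be a finite symmetric set containing $A\cup E\cup\{1\}$. The set $D=F^2BF^2$ is in $\Ic$. Take $g$ as in Definition \ref{DefIdeal}. To an expression
\begin{equation}\label{EqExpr}
\gamma=\gamma_0(a_1^{-1}gb_1)^{\e_1}\gamma_1\cdots(a_n^{-1}gb_n)^{\e_n}\gamma_n\qquad(n\geq0,\ \gamma_i\in\Gamma,\ a_i,b_i\in A)
\end{equation}
give the weight $\sum\ell(\gamma_i)+\sum\omega(a_i,b_i)$. Only finitely many numbers below $M$ occur as weights, and they all lie in $S$. Let $\ell'(\gamma)$ be the minimum of $M$ and the weights of the expressions of $\gamma$. Then $\ell'$ is a length with finitely many values, $\ell'\leq\ell$, and $\ell'(a^{-1}gb)\leq\omega(a,b)$.

Suppose that $\ell'(\gamma)<M$. Among the expressions of $\gamma$ of weight $\ell'(\gamma)$, choose one with $n$ minimal. All its $\gamma_i$ lie in $B$. We claim that, if $n\geq1$, replacing $g$ by $t$ in it gives an $FBF$-word $w_\gamma$. If not, some subexpression $(a_i^{-1}gb_i)^{\e_i}\gamma_i(a_{i+1}^{-1}gb_{i+1})^{-\e_i}$ cancels. When $\e_i=1$, this means that $\gamma_i=b_i^{-1}b_{i+1}$, and the subexpression equals $a_i^{-1}a_{i+1}$. By \eqref{EqC2}, the length of this element is at most the weight of the subexpression. Merging it with $\gamma_{i-1}$ and $\gamma_{i+1}$ lowers $n$ and does not raise the weight, a contradiction. The case $\e_i=-1$ is symmetric.

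It follows that $\{\ell'<M\}\subset B\cup W(D,g)$, so $\ell'$ is small.

If $\gamma\in E$ and $\ell'(\gamma)<\ell(\gamma)$, then $n\geq1$ and $\gamma^{-1}w_\gamma$ is a $D$-word with value $1$. This is excluded, so $\ell'=\ell$ on $E$.

Finally, suppose that $\gamma=a^{-1}gb$ has $\ell'(\gamma)<\omega(a,b)$. We cannot have $n=0$, since the $D$-word $(a\gamma_0b^{-1})t^{-1}$ would have value $1$. So $aw_\gamma b^{-1}t^{-1}$ has coefficients in $D$ and value $1$, and its last two letters $t^{\pm1}$ must cancel. If $n\geq2$, what remains is a $D$-word with value $1$. Hence $n=1$, $\e_1=1$, $b_1\gamma_1b^{-1}=1$ and $a\gamma_0a_1^{-1}=1$. The weight is then $d(a,a_1)+\omega(a_1,b_1)+d(b_1,b)$, which is at least $\omega(a,b)$ by \eqref{EqC1}. This is again a contradiction.
\end{proof}

\begin{lemma}\label{LemFaithful}
If $\ell$ is small and $\gamma\neq1$, then $\ell(g^{-1}\gamma g)=M$ for some $g\in\Gamma$.
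\end{lemma}

\begin{proof}
Apply Definition \ref{DefIdeal} to $\{\ell<M\}\cup\{\gamma\}$, and use the words $t^{-1}\gamma th^{-1}$ with $\ell(h)<M$.
\end{proof}

\begin{proof}[Proof of Theorem D]
List all pairs $(A,\omega)$, with $A\subset\Gamma$ finite and $\omega:A\times A\to S$, so that each occurs infinitely often. List also $\Gamma\setminus\{1\}=\{\gamma_1,\gamma_2,\dots\}$. We construct small lengths $\ell_m$ and increasing finite sets $E_m$ with $\ell_m=\ell_{m-1}$ on $E_{m-1}$. Start with $E_0=\{1\}$ and $\ell_0=M$ outside $1$.

If the $m$-th pair is compatible with $\ell_{m-1}$, obtain $\ell_m$ and $g$ from Lemma \ref{LemGlue} with $E=E_{m-1}$, and put $A^{-1}gA$ into $E_m$. Otherwise let $\ell_m=\ell_{m-1}$. In both cases, put into $E_m$ also $\gamma_m$ and a conjugate of $\gamma_m$ of $\ell_m$-length $M$, given by Lemma \ref{LemFaithful}.

The sequence $(\ell_m)$ is eventually constant at each point. Its limit is a length $\ell$, with pseudo-metric $d$. Let $Y$ be the metric quotient of $(\Gamma,d)$. The group $\Gamma$ acts isometrically on $Y$. The action is faithful, because every $\gamma\neq1$ has a conjugate of length $M$. A pair compatible with $\ell$ is compatible with $\ell_m$ for all large $m$. Therefore, for each such pair, there is $g$ with
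\[d(a,gb)=\omega(a,b)\qquad(a,b\in A).\]

Let $A\neq\emptyset$, let $f:A\to S$ satisfy \eqref{EqKatetov}, and fix $a_0\in A$. The map $\omega(a,b)=\min(M,f(a)+d(a_0,b))$ is compatible with $\ell$ by the triangle inequality, and the point $ga_0$ realizes $f$. So $Y$ is isometric to $\U_S$.

Next let $x_1,\dots,x_n,y_1,\dots,y_n\in\Gamma$ satisfy $d(x_i,x_j)=d(y_i,y_j)$, and let $A$ consist of these elements. The map
\[\omega(a,b)=\min\big(M,\ \min_i\,(d(a,y_i)+d(x_i,b))\big)\]
is also compatible with $\ell$, and it yields $g$ with $d(y_i,gx_i)=0$ for all $i$. So the action is homogeneous.
\end{proof}

\section{Actions of weakly hyperbolic groups on the Random Graph}

\noindent Let a countable group $\Gamma$ act isometrically on a geodesic hyperbolic space $X$. Assume that the action is \emph{of general type}, meaning that there are two loxodromic elements with no common fixed point in $\partial X$. Fix $o\in X$, put $|\gamma|=d(o,\gamma o)$, and write $(x|y)$ for the Gromov product at $o$. We use the following standard facts, for which see \cite[Chapters 3, 6 and 7]{DSU17}. There is $\delta$ such that, on $X\cup\partial X$,
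\begin{gather}
(x|z)\geq\min\{(x|y),(y|z)\}-\delta,\label{EqHyp}\\
(\gamma x|\gamma y)=(x|y)+|\gamma|-(x|\gamma^{-1}o)-(y|\gamma^{-1}o),\label{EqBase}
\end{gather}
where \eqref{EqBase} is exact on $X$ and holds up to $\delta$ in general. After rescaling $X$, the boundary has a complete metric comparable to $e^{-(\cdot|\cdot)}$, for which $\Gamma$ acts by bi-Lipschitz maps. The limit set $\Lambda$ is closed, perfect and minimal. The pairs of fixed points of loxodromic elements are dense in $\Lambda^2$. The action on $\Lambda$ is \emph{topologically free} if the fixed set of each $\gamma\neq1$ is nowhere dense in $\Lambda$.

The limit set of a Schottky subgroup maps onto the boundary of a free group by a H\"older map. So we can fix $s>0$ such that $\Lambda$ is not $s$-null. By minimality, closed $s$-null subsets of $\Lambda$ are nowhere dense in $\Lambda$.

For $D\subset\Gamma$, let $L(D)\subset\Lambda$ be the set of boundary points in the closure of $(D\cup D^{-1})o$. Put
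\[\Ic=\Big\{D\subset\Gamma\,:\,\sum_{h\in D}e^{-s|h|}<\infty\text{ and }L(D)\text{ is $s$-null}\Big\}.\]

\begin{theorem}\label{ThmHyp}
If $\Gamma\curvearrowright\Lambda$ is topologically free, then $\Ic$ is a ping-pong ideal.
\end{theorem}

\noindent The first axiom is clear. For the second, fix a symmetric $D\in\Ic$ containing $1$. Two lemmas are needed.

\begin{lemma}\label{LemPoints}
There are $\xi^{\pm}\in\Lambda$ and $C$ such that, for $h\in D$, we have $(ho|\xi^\pm)\leq C$, and $(\xi^{-\e}|h\xi^{\e'})\leq C$ whenever $(\e,h,\e')$ is reduced.
\end{lemma}

\begin{proof}
By Baire's theorem there are $\xi^\pm\in\Lambda\setminus L(D)$ with trivial stabilizers and distinct orbits. As $\xi^\pm\notin L(D)$, the products $(ho|\xi^\pm)$ are bounded by some $C_0$. By \eqref{EqBase}, $(h\xi^{\e'}|ho)\geq|h|-C_0-\delta$. So \eqref{EqHyp} gives $(\xi^{-\e}|h\xi^{\e'})\leq C_0+\delta$ once $|h|$ is large. Only finitely many $h\in D$ remain. For these the product is finite, because $\xi^{-\e}\neq h\xi^{\e'}$.
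\end{proof}

\noindent Given $R$, choose a power $g$ of a suitable loxodromic element with $(g^{\pm1}o|\xi^\pm)\geq R$. Then $|g|\geq R$. Below, $O(1)$ denotes a quantity bounded independently of $R$ and of the word considered.

\begin{lemma}\label{LemChain}
Let $R$ be large, let $w$ be a $D$-word as in \eqref{EqWord}, and put $p_i=h_0g^{\e_1}\cdots h_{i-1}g^{\e_i}$ for $1\leq i\leq n$. Then:
\begin{enumerate}
\item $|w(g)|\geq\sum_i|h_i|+n(R-O(1))$;
\item $(p_io|w(g)o)\geq|p_i|-O(1)$ and $(h_0o|w(g)o)\geq|h_0|-O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $h\in D$, \eqref{EqHyp} gives $(ho|g^\e o)\leq C+\delta$. From \eqref{EqBase} and \eqref{EqHyp} we then get
\begin{align*}
|hg^\e|&\geq|h|+R-O(1),&(ho|hg^\e o)&\geq|h|-O(1),\\
(g^\e ho|\xi^\e)&\geq R-O(1),&(hg^\e o|h\xi^\e)&\geq R-O(1).
\end{align*}
Put $u_i=h_{i-1}g^{\e_i}$ for $i\leq n$, $u_{n+1}=h_n$ and $p_{n+1}=w(g)$. The second line and Lemma \ref{LemPoints} show that $(u_i^{-1}o|u_{i+1}o)\leq K:=C+2\delta$ for $1\leq i\leq n$.

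We claim that $(p_i^{-1}o|u_{i+1}o)\leq K+\delta$ for $1\leq i\leq n$. This holds for $i=1$. If it holds for $i-1$, then
\[(p_i^{-1}o|u_i^{-1}o)=|u_i|-(p_{i-1}^{-1}o|u_io)>K+\delta,\]
and \eqref{EqHyp} gives it for $i$. Hence
\[|p_{i+1}|\geq|p_i|+|u_{i+1}|-2(K+\delta),\qquad(p_io|p_{i+1}o)\geq|p_i|-K-\delta.\]
The first inequality proves $(1)$, and shows that $|p_{i+1}|\geq|p_i|+\delta$ for $i<n$. The second one, with \eqref{EqHyp} and downward induction on $i$, gives $(p_io|p_{n+1}o)\geq|p_i|-K-2\delta$. The last assertion follows from the case $i=1$ and the first line of estimates above.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{ThmHyp}]
Let $Z=\sum_{h\in D}e^{-s|h|}$ and $W=W(D,g)$. For large $R$, Lemma \ref{LemChain}(1) shows that $1\notin W$ and that, summing over all $D$-words,
\begin{equation}\label{EqSum}
\sum_we^{-s|w(g)|}\leq\sum_{n\geq1}2^nZ^{n+1}e^{-sn(R-O(1))}<\infty.
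\end{equation}
Let $\eta\in L(W)$. Write $\eta=\lim w_m(g)o$ with $(w_m)$ as in Remark \ref{RmkDiagonal}.

In type (I) we have $|h^{(m)}|\to\infty$. The part of $w_m$ after $p$ is either $h^{(m)}$ or a $D$-word starting with $h^{(m)}$. By Lemma \ref{LemChain}(2), $h^{(m)}o\to p(g)^{-1}\eta$. So $\eta$ lies in the $s$-null set $\Gamma L(D)$.

In type (II), Lemma \ref{LemChain}(2) shows that $\eta$ lies in $\{\zeta\in\partial X:(w(g)o|\zeta)\geq|w(g)|-O(1)\}$ for infinitely many $D$-words $w$. The diameter of this set is at most a constant times $e^{-|w(g)|}$. By \eqref{EqSum}, such points $\eta$ form an $s$-null set. Thus $W\in\Ic$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Theorems \ref{ThmHyp} and D give $(5)\Rightarrow(2)$. Clearly $(2)$ implies $(1)$ and $(3)$, and $(1)\Rightarrow(4)$ is Proposition \ref{PropMIF}. A normal subgroup acting non-trivially on $\Lambda$ is of general type (see \cite[Section 2]{Ry26}), so it is not locally finite. Hence $(3)\Rightarrow(4)$ by the Hull--Osin dichotomy.

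For completeness we prove Rybak's implication $(4)\Rightarrow(5)$. Suppose that $\gamma\neq1$ fixes a non-empty open subset of $\Lambda$ pointwise. Fix $\xi_1\neq\xi_2$ in $\Lambda$ and let $U_i=\{\eta\in\Lambda:(\eta|\xi_i)\geq R\}$. Conjugating $\gamma$ by powers of loxodromic elements gives $a_i\neq1$ acting trivially on $\Lambda\setminus U_i$. For each $x\in\Gamma$ there is $i$ with $(x^{-1}o|\xi_i)\leq(\xi_1|\xi_2)+\delta$. By \eqref{EqBase}, any two points of $xU_i$ then have product at least $R-O(1)$, uniformly in $x$. So, for large $R$, the set $xU_i$ misses some $U_j$, and $[xa_ix^{-1},a_j]=1$.

In $\Gamma*\langle t\rangle$, finitely many non-trivial normal subgroups always have a non-trivial intersection. A non-trivial element common to the normal closures of the four words $[ta_it^{-1},a_j]$ is a mixed identity of $\Gamma$.
\end{proof}

\section{Ping-pong ideals in projective groups}

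\noindent Let $\Omega$ be $\C$ or $\overline{\Q}_p$, with its usual absolute value. Every finite subset of $\Omega$ lies in a local subfield. Give $V=\Omega^N$, $N\geq2$, the Hermitian norm or the sup norm respectively. Give $\PP(V)$ and $\PP(V^*)$ the metric $\|y\wedge z\|/\|y\|\|z\|$, for which projective maps are bi-Lipschitz. Limits of elements of $\PGL(V)$ are taken in $\PP(\End V)$, where every finitely generated subgroup is relatively compact. Put $\kappa(\gamma)=\|\wedge^2\gamma\|/\|\gamma\|^2\leq1$.

\begin{theorem}\label{ThmProj}
Let $\Gamma<\PGL(V)$ be countable, and let $\Gamma_0<\Gamma$ be finitely generated, Zariski connected and irreducible on $V$. Suppose that there are $f_m\in\Gamma_0$ with $f_m^{\pm1}\to\pi^\pm$, where $\pi^\pm$ have rank one, and that for every $\gamma\in\Gamma\setminus\{1\}$ there is $x\in\Gamma_0$ with
\begin{equation}\label{EqTransverse}
\pi^-x^{-1}\gamma x\pi^+\neq0.
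\end{equation}
Then $\Gamma$ has a ping-pong ideal.
\end{theorem}

\noindent For non-zero $A,A'\in\End V$, the condition $AxA'\neq0$ defines a non-empty Zariski open subset of $\Gamma_0$. So does $Ax^{-1}A'\neq0$, and finitely many such conditions can be met at once.

Let $v_0$ span $\im\pi^+$, and let $\varphi_0\in V^*$ have kernel $\ker\pi^-$. Let $\Lambda\subset\PP(V)\times\PP(V^*)$ be the closure of the $\Gamma_0$-orbit of $\xi_0=(v_0,\varphi_0)$. It is compact. We represent its points by pairs of unit vectors.

\begin{lemma}\label{LemLambda}
The set $\Lambda$ has the following properties.
\begin{enumerate}
\item It is $\Gamma_0$-minimal. A Zariski closed set not containing $\Lambda$ meets it in a nowhere dense subset.
\item For any $(v^\pm,\varphi^\pm)\in\Lambda$ there are $g_m\in\Gamma_0$ with $g_m^\e\to v^\e\otimes\varphi^{-\e}$ for both signs $\e$.
\item There is $s>0$ with the following property. If $Y\subset\PP(V)$ and $Y^*\subset\PP(V^*)$ are compact $s$-null sets of points over some local subfield, then
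\[\{(v,\varphi)\in\Lambda:\varphi(y)=0\text{ for some }y\in Y,\text{ or }\psi(v)=0\text{ for some }\psi\in Y^*\}\]
is closed and nowhere dense in $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$. Given $\xi=(v,\varphi)$, choose $x\in\Gamma_0$ with $\pi^+xv\neq0$ and $\varphi x^{-1}\pi^-\neq0$. Then $f_mx\xi\to\xi_0$, which proves minimality. If a Zariski closed set has interior in $\Lambda$, then finitely many of its translates cover $\Lambda$. The Zariski closure of $\Lambda$ is irreducible, so the set contains $\Lambda$.

$(2)$. The pairs with this property form a closed subset of $\Lambda^2$. Replacing $g_m$ by $ag_mb^{-1}$ shows that it is $\Gamma_0\times\Gamma_0$-invariant. It contains $(\xi_0,\xi_0)$: take $g_m=f_mxf_m^{-1}$ with $\pi^+x^{\pm1}\pi^-\neq0$.

$(3)$. Let $\Gamma_0$ be defined over the local field $k$. Let $\mu$ be the uniform measure on a finite symmetric generating set, and let $\nu$ be a $\mu$-stationary probability measure on $\Lambda$. By minimality, $\nu$ has full support. The group $\Gamma_0$ is strongly irreducible and proximal on $k^N$ and on its dual. Guivarc'h's regularity theorem \cite[Theorem 14.1]{BQ16} therefore applies to both projections of $\nu$. It gives $s>0$ and $C$ such that
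\[\nu\{(v,\varphi):|\psi(v)|\leq r\}\leq Cr^s,\qquad\nu\{(v,\varphi):|\varphi(y)|\leq r\}\leq Cr^s\]
for all $r>0$ and all unit $\psi,y$ over $k$. The same holds over a finite extension of $k$, with the same $s$ and another $C$, as one sees by expanding $\psi$ and $y$ in a $k$-basis of the extension. Covering $Y$ and $Y^*$ by sets of diameters $r_i$ with $\sum r_i^s$ small, we find that the set in $(3)$ is $\nu$-null. It is closed by compactness, hence nowhere dense.
\end{proof}

\noindent Fix this $s$. For $D\subset\Gamma$, let $L(D)\subset\PP(\End V)$ be the set of limits of sequences of pairwise distinct elements of $D\cup D^{-1}$. Let $\Ic$ consist of the sets $D$ such that:
\begin{itemize}
\item $D$ lies in a finitely generated subgroup;
\item $\sum_{h\in D\cup D^{-1}}\kappa(h)^s<\infty$, so that each element of $L(D)$ has the form $y\otimes\psi$;
\item the two projections of $L(D)$, to $\PP(V)$ and to $\PP(V^*)$, are $s$-null.
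\end{itemize}
The first axiom of Definition \ref{DefIdeal} is clear. Fix a symmetric $D\in\Ic$ containing $1$, and represent its elements by matrices of norm $1$.

\begin{lemma}\label{LemFlags}
There are $(v^\pm,\varphi^\pm)\in\Lambda$ and $c\in(0,1]$ such that $|\varphi^{-\e}(hv^{\e'})|\geq c$ for all reduced triples $(\e,h,\e')$ with $h\in D$.
\end{lemma}

\begin{proof}
For $\gamma\neq1$, the set $\{\varphi(\gamma v)=0\}$ is nowhere dense in $\Lambda$, by \eqref{EqTransverse} and Lemma \ref{LemLambda}(1). Choose $(v^+,\varphi^+)$ outside these countably many sets, and outside the set which Lemma \ref{LemLambda}(3) associates with the projections of $L(D)$. Choose $(v^-,\varphi^-)$ outside the same sets, and also outside $\{\varphi(\gamma v^+)=0\}$ and $\{\varphi^+(\gamma v)=0\}$ for all $\gamma\in\Gamma$. These last sets are nowhere dense by irreducibility. Now $\varphi^{-\e}(hv^{\e'})\neq0$ for all reduced triples, and also for all signs when $h\in L(D)$. The lemma follows by compactness.
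\end{proof}

\begin{proof}[End of the proof of Theorem \ref{ThmProj}]
Let $0<\eta\leq c^2/8$. By Lemma \ref{LemLambda}(2), there is $g\in\Gamma_0$ such that $g^\e$ is represented by a matrix $g_\e$ with $\|g_\e-v^\e\otimes\varphi^{-\e}\|\leq\eta$, for both signs. Then $\|\wedge^2g_\e\|\leq2\eta$. We evaluate words using these matrices.

Put $B^\e=\{y\in V:\|y-v^\e\|\leq c/2\}$. If $(\e,h,\e')$ is reduced, $h\in D$ and $y\in B^{\e'}$, then $\lambda=\varphi^{-\e}(hy)$ satisfies $|\lambda|\geq c/2$ and $\|g_\e hy-\lambda v^\e\|\leq2\eta$. Thus
\begin{equation}\label{EqCone}
g_\e hy\in\lambda B^\e,\qquad|\lambda|\geq c/2.
\end{equation}
Taking $\e=\e'$, we also see that $\|hy\|\geq c/2$ for all $h\in D$ and $y\in B^\pm$.

For a $D$-word $w$ as in \eqref{EqWord}, set
\[\theta(w)=(2/c)^{2n+2}(2\eta)^n\prod_i\kappa(h_i).\]
Take $\eta$ so small that $\theta(w)<1$ for all $w$ and $\sum_w\theta(w)^s<\infty$; the sum is bounded by a geometric series as in \eqref{EqSum}. Say that $\e$ \emph{follows} $w$ if $(\e_n,h_n,\e)$ is reduced. For instance, $\e_n$ follows $w$. If $\e$ follows $w$, then \eqref{EqCone} gives $\|w(g)y\|\geq(c/2)^{n+1}$ on $B^\e$, and hence
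\begin{equation}\label{EqTheta}
\|\wedge^2w(g)\|\leq\theta(w)\|w(g)y\|^2\qquad(y\in B^\e).
\end{equation}
So $w(g)B^\e$ has diameter at most $4\theta(w)$ in $\PP(V)$, and $\kappa(w(g))\leq\theta(w)$. Since $\kappa(1)=1$, the set $W=W(D,g)$ does not contain $1$. It also satisfies the first two conditions defining $\Ic$.

Let $y\otimes\psi\in L(W)$ be the limit of $w_m(g)$, with $(w_m)$ as in Remark \ref{RmkDiagonal}. Let $y_m=w_m(g)v^\e$, where $\e$ follows $w_m$. If $\psi(z)\neq0$, then $w_m(g)z\to y$ in $\PP(V)$. By \eqref{EqTheta}, the distance from $w_m(g)z$ to $y_m$ is $O(\theta(w_m))$, which tends to $0$. Hence $y_m\to y$ in $\PP(V)$.

In type (I), \eqref{EqCone} shows that $y_m$ is proportional to $p(g)h^{(m)}z_m$ with $z_m\in B^+\cup B^-$. We may assume that $h^{(m)}$ converges to some $y'\otimes\psi'\in L(D)$. As $\|h^{(m)}z_m\|\geq c/2$, we get $y=p(g)y'$ in $\PP(V)$. In type (II), $y$ lies in the closure of $w(g)B^\e$ for infinitely many pairs $(w,\e)$ in which $\e$ follows $w$. In each case the possible points $y$ form an $s$-null set.

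The inequalities of Lemma \ref{LemFlags} are preserved by transposition, which exchanges $v^\e$ and $\varphi^{-\e}$. So the same argument applies to the points $\psi$, and $W\in\Ic$.
\end{proof}

\section{Mixed identities in automorphism groups of Lie algebras}

\noindent Let $\g$ be a complex semisimple Lie algebra, $G$ its adjoint group, and $\Pi$ the set of nodes of its Dynkin diagram, numbered as in Bourbaki. Let $\gamma\in\Aut(\g)$, with fixed subalgebra $\g^\gamma$. The $G$-orbit of $(\bb,\gamma\bb)$ is constant on a dense open set of Borel subalgebras $\bb$, which we call \emph{generic}.

Let $\bb$ be generic, with nilradical $\nn$. Choose a Cartan subalgebra $\mathfrak t\subset\bb\cap\gamma\bb$, with root vectors $e_\alpha$, and identify $\Pi$ with the simple roots. Choose $u\in\exp(\nn)$ such that $\gamma u$ normalizes $\mathfrak t$, and let $\tau$ be the induced automorphism of the root system. Put
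\[J(\gamma)=\{\alpha\in\Pi:e_\alpha\in\gamma\nn\}=\{\alpha\in\Pi:\tau^{-1}\alpha>0\},\qquad O(\gamma)=\Pi\setminus J(\gamma).\]
These sets depend only on $\gamma$, and they are equivariant under conjugation in $\Aut(\g)$. This section is devoted to the following statement.

\begin{theorem}\label{ThmCommon}
Let $\g$ be simple and $\Delta<\Aut(\g)$. If no non-trivial element of $\Delta*\langle t\rangle$ takes the value $1$ on all of $G$, then the sets $O(\gamma)$, $\gamma\in\Delta\setminus\{1\}$, have a common node.
\end{theorem}

\noindent Let $V_\lambda$ be the irreducible module of highest weight $\lambda$, and let $\supp\lambda=\{\alpha\in\Pi:\langle\lambda,\alpha^\vee\rangle\neq0\}$. Write $v_\bb\in V_\lambda$ and $\varphi_\bb\in V_\lambda^*$ for highest weight vectors with respect to $\bb$. In the first lemma $\g$ need not be simple.

\begin{lemma}\label{LemOpp}
Let $\gamma\in\Aut(\g)$.
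\begin{enumerate}
\item If $\bb$ is generic and $\alpha\in J(\gamma)$, then $\gamma e_\alpha=e_\alpha$ and $\tau\alpha=\alpha$.
\item If $V_\lambda$ has a non-zero $\g^\gamma$-invariant linear form, then $\supp\lambda\subset O(\gamma)$.
\item Suppose that the diagram automorphism of $\gamma$ fixes $\lambda$, so that $\gamma$ acts projectively on $V_\lambda$. If $\supp\lambda\subset O(\gamma)$, then $\varphi_\bb(\gamma v_\bb)\neq0$ for generic $\bb$. Otherwise $\varphi_\bb(\gamma v_\bb)=0$ for all $\bb$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$. For $X\in\g$ and small $z$, the pair $(e^{zX}\bb,e^{z\gamma X}\gamma\bb)$ stays in one $G$-orbit. Differentiating gives $Y\in\g$ with $X-Y\in\bb$ and $\gamma X-Y\in\gamma\bb$. So $(1-\gamma)\g\subset\bb+\gamma\bb$. Taking orthogonals for the Killing form, we get $\nn\cap\gamma\nn\subset\g^\gamma$, and thus $\gamma e_\alpha=e_\alpha$. Now $u^{-1}e_\alpha=(\gamma u)^{-1}e_\alpha$ is a root vector for $\tau^{-1}\alpha$ with a non-zero component along $e_\alpha$. Hence $\tau\alpha=\alpha$.

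$(2)$. If $\alpha\in J(\gamma)\cap\supp\lambda$, then $v_\bb\in e_\alpha V_\lambda$. By $(1)$, an invariant form kills $v_\bb$ for all generic $\bb$, and these vectors span $V_\lambda$.

$(3)$. The vector $\gamma v_\bb=\gamma uv_\bb$ has the extreme weight $\tau\lambda$. So $\varphi_\bb(\gamma v_\bb)\neq0$ exactly when $\tau\lambda$ is the lowest weight, that is, when $\langle\lambda,\tau^{-1}\alpha^\vee\rangle\leq0$ for all $\alpha\in\Pi$. This is automatic for $\alpha\notin J(\gamma)$. For $\alpha\in J(\gamma)$ it means that $\alpha\notin\supp\lambda$. Finally, vanishing for generic $\bb$ implies vanishing for all $\bb$.
\end{proof}

\noindent From now on $\g$ is simple. Let $\iota$ be the opposition involution of $\Pi$, and let $w_J$ be the longest element of the Weyl group of $J\subset\Pi$.

\begin{lemma}[cf.\ \cite{PVM19}]\label{LemList}
For $\gamma\neq1$, the set $O(\gamma)$ is non-empty and $\iota$-invariant. Moreover:
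\begin{enumerate}
\item In type $A_n$, it is $\{1,\dots,i\}\cup\{n+1-i,\dots,n\}$ for some $i\geq1$, or else $n$ is odd, $\gamma$ is outer and it is $\{2,4,\dots,n-1\}$.
\item In types $B_n,C_n,D_n$ other than $D_4$, it is a singleton or contains $2$.
\item In the exceptional types, it is a singleton or contains the node $1$ (the node $8$ for $E_8$).
\item In type $D_4$, it is a singleton, or $\Pi$, or a pair $\{2,i\}$ with $\gamma$ inner, or $\{1,3,4\}$ with $\gamma$ inducing a diagram automorphism of order $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=J(\gamma)$. If $J=\Pi$, then $\gamma$ fixes every generic $\nn$ pointwise, so $\gamma=1$.

By Lemma \ref{LemOpp}(1), $\sigma=-w_J\tau^{-1}$ sends simple roots to positive roots. So it is a diagram automorphism, namely $\iota\bar\gamma^{-1}$, where $\bar\gamma$ is the one induced by $\gamma$. The set $J$ is stable under $\sigma$. It is stable under $\bar\gamma$ by equivariance, hence under $\iota$. We have two rules.
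\begin{itemize}
\item[(a)] $\sigma$ preserves each component of $J$ and acts on it by its opposition involution.
\item[(b)] If $\beta\notin J$ and $\sigma\beta=\beta$, the component of $\beta$ in $J\cup\{\beta\}$ is not of type $A_2$.
\end{itemize}
Rule (a) holds because $\sigma=-w_J$ on $J$.

Suppose that (b) fails, with component $\{\alpha,\beta\}$. Let $\mathfrak q\supset\bb$ be the parabolic subalgebra whose Levi factor $\mathfrak m\supset\mathfrak t$ has simple roots $J\cup\{\beta\}$. Since $\tau^{-1}=-w_J\sigma$, the subalgebra $\gamma\mathfrak q$ is opposite to $\mathfrak q$, and $\mathfrak q\cap\gamma\mathfrak q=\mathfrak m$. Composing $\gamma$ with the projection $\gamma\mathfrak q\to\mathfrak m$ gives an automorphism $\gamma'$ of $\mathfrak m$. For every Borel subalgebra $\bb'\subset\mathfrak q$ we have
\[\bb'\cap\gamma\bb'=(\bb'\cap\mathfrak m)\cap\gamma'(\bb'\cap\mathfrak m).\]
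As $\tau^{-1}\alpha=\alpha$ and $\tau^{-1}\beta=-\alpha-\beta$, the map $\gamma'$ restricts to an outer automorphism of the corresponding ideal $\mathfrak{sl}_3$. Such an automorphism sends some Borel subalgebra to an opposite one, because no non-degenerate bilinear form in dimension $3$ is alternating. Changing $\bb$ in this ideal therefore lowers $\dim(\bb\cap\gamma\bb)$. But this dimension is minimal at generic $\bb$. This proves (b).

The list follows from the two rules. In type $A_n$, if $\sigma\neq1$ then $J$ is a central interval or empty. If $\sigma=1$, then the nodes of $J$ are isolated, and (b) forces $J=\emptyset$ or $J=\{1,3,\dots,n\}$.

The remaining statements are trivial in rank two. In types $B,C,D$ of higher rank, suppose that $2\in J$. By (a), its component is $\{2\}$ or, up to a symmetry of $D_4$, $\{2,\dots,n\}$. In the first case (b) forces type $D_4$ with $\sigma$ of order $3$. In type $D_4$ with $2\notin J$, rule (b) excludes $|J|=1$, and $|J|=2$ gives $\sigma=1$ by (a).

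In the exceptional types, suppose that the indicated node lies in $J$. If $\sigma\neq1$, the type is $E_6$ and $J=\Pi\setminus\{2\}$. If $\sigma=1$, either $J=\{1,2,3\}$ in $F_4$, or the node is isolated in $J$. In the latter case the rules produce further isolated nodes of $J$: the node $3$ in $F_4$, the node $4$ in $E_6$ and $E_7$, and the nodes $6$ and $4$ in $E_8$. Then $\beta=4$ in type $F_4$, or $\beta=2$ in type $E$, violates (b).
\end{proof}

\begin{lemma}\label{LemPair}
Let $\gamma_1,\gamma_2\neq1$ satisfy $O(\gamma_1)\cap O(\gamma_2)=\emptyset$. Then some non-trivial element of $P=\langle\gamma_1\rangle*t\langle\gamma_2\rangle t^{-1}$ takes the value $1$ on all of $G$.
\end{lemma}

\begin{proof}
Let $\mathcal A_i$ be the $G$-module of polynomial functions on the $G$-conjugacy class of $\gamma_i$. If $V_\lambda$ is a submodule, evaluation at $\gamma_i$ is a non-zero $\g^{\gamma_i}$-invariant form on it, so $\supp\lambda\subset O(\gamma_i)$. Since $V_\lambda^*=V_{\iota\lambda}$ and the sets $O(\gamma_i)$ are disjoint and $\iota$-invariant, the $G$-invariants of $\mathcal A_1\otimes\mathcal A_2$ are constant. Hence, for $w\in P$, the trace of $w(x)$ on $\g$ does not depend on $x\in G$. In particular, if $w(x_0)=1$ for one $x_0$, then $w(x)$ is unipotent for all $x$.

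Every automorphism of $\g$ stabilizes a Borel subalgebra \cite[Section 7]{St68}. Choose $x_0$ such that $\gamma_1$ and $x_0\gamma_2x_0^{-1}$ stabilize the same one. They then generate a solvable group. Unless both $\gamma_i$ are involutions, it follows that $N=\{w\in P:w(x_0)=1\}$ contains a non-abelian free group. For each $x$, the image of $N$ is unipotent, hence nilpotent of class less than $\dim\g$. A long iterated commutator in $N$ gives the required element.

Suppose that both $\gamma_i$ are involutions. Every involution is $G$-conjugate into the finite group generated by the automorphisms preserving a pinning and the $2$-torsion of its torus. So we can choose $x_0$ such that $\gamma_1$ and $x_0\gamma_2x_0^{-1}$ generate a finite group, of order $k$ say. It lies in a maximal compact subgroup $K$ of $\Aut(\g)$. Let $w=(\gamma_1t\gamma_2t^{-1})^k$. For $x\in(K\cap G)x_0$, the element $w(x)$ is unipotent and lies in $K$, so it is trivial. These $x$ are Zariski dense in $G$.
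\end{proof}

\begin{lemma}\label{LemTriality}
In type $D_4$, suppose that $O(a)=\{1,3,4\}$ and $O(h)=\{1,2\}$. Then every $G$-conjugate $z$ of $h$ satisfies $[[z,aza^{-1}],a^2za^{-2}]=1$.
\end{lemma}

\begin{proof}
We first identify $a$. The highest weight of $\g$ has support $\{2\}$. By Lemma \ref{LemOpp}(2), no non-zero element of $\g$ commutes with $\g^a$. So the unipotent part of $a$ is trivial, and $a$ stabilizes a pair $\mathfrak t\subset\bb$ \cite[Section 7]{St68}.

By Lemma \ref{LemOpp}(3), $aX$ is orthogonal to $X$ whenever $X$ is conjugate to a root vector. Suppose that $ae_\beta=\mu e_\beta$. Applying this to the nilpotent element $X=e_\beta+h_\beta-e_{-\beta}$ of the corresponding $\mathfrak{sl}_2$ gives $2-\mu-\mu^{-1}=0$, so $\mu=1$. Taking $\beta=\alpha_2$ and $\beta=\alpha_1+\alpha_2+\alpha_3+\alpha_4$, we find $ae_{\alpha_2}=e_{\alpha_2}$ and $a^3e_{\alpha_1}=e_{\alpha_1}$. Thus $a$ preserves a pinning, and it is the standard triality. We may therefore identify the $8$-dimensional orthogonal module of the node $1$ with the complex octonions $\mathbb O$ in such a way that $\g^a={\rm Der}(\mathbb O)$.

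Next we identify $h$. It is inner, so it lifts to ${\rm SO}(\mathbb O)$. For generic $\bb$, take an adapted basis $x_{\pm1},\dots,x_{\pm4}$. Then $h$ fixes $e_{\alpha_3}=x_3\wedge x_{-4}$ and $e_{\alpha_4}=x_3\wedge x_4$, so $x_3$ is an eigenvector. It follows that one eigenspace $F$ meets a dense set of isotropic $3$-spaces non-trivially. In the $6$-dimensional quadric, a generic plane misses any given subvariety of dimension at most $3$. Hence $\dim F\geq6$. The eigenvalue is then $\pm1$, and we choose the lift so that it is $1$.

By Lemma \ref{LemOpp}(3), some isotropic $y$ has $\langle hy,y\rangle\neq0$. So $u=hy-y$ is not isotropic. If $r_u$ is the reflection along $u$, then $r_uh$ fixes $F+\C y$ and has determinant $-1$. Thus $h$, and each of its conjugates, is a product of two reflections.

By density it now suffices to prove the relation for $z=r_ur_v$ with $u,v$ generic. Then $u,v$ generate a quaternion subalgebra $\mathbb H$, and $z\in{\rm SO}(\mathbb H)$. The derivations vanishing on $\mathbb H$ form a long root $\mathfrak{sl}_2$ of $\g^a$, whose fixed space is $\mathbb H$. It is conjugate under $\Aut(\mathbb O)$ to the $\mathfrak{sl}_2$ of the highest root of $\g$. So its centralizer in $\g$ is a sum of three copies of $\mathfrak{sl}_2$, which $a$ permutes cyclically. The subalgebra $\mathfrak{so}(\mathbb H)$ is an ideal of this centralizer, hence the sum of two of the copies.

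We can thus name the corresponding commuting subgroups $A,A',A''$ of $G$ so that $z\in AA'$, $aza^{-1}\in A'A''$ and $a^2za^{-2}\in A''A$. Then $[z,aza^{-1}]$ lies in $A'$, and it commutes with $a^2za^{-2}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{ThmCommon}]
By Lemma \ref{LemPair}, the sets $O(\gamma)$, $\gamma\in\Delta\setminus\{1\}$, meet pairwise. So we may assume that none is a singleton, and we apply Lemma \ref{LemList}. In type $A_n$, they all contain $2$ if $\{2,4,\dots,n-1\}$ occurs, and they all contain $1$ otherwise. In the other types there is a common node, except possibly in type $D_4$ when both $\{1,3,4\}$ and a pair $\{2,i\}$ occur. After renumbering so that $i=1$, Lemma \ref{LemTriality} excludes this case, because substituting $z=tht^{-1}$ in its relation gives a non-trivial element of $\Delta*\langle t\rangle$.
\end{proof}

\section{Actions of linear groups on the Random Graph}

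\begin{theorem}\label{ThmLinear}
Let $\g$ be complex semisimple, and let $\Gamma<\Aut(\g)$ be countable with $\Gamma\cap G$ Zariski dense in $G$. If $\Theta=\bigcap_{\gamma\in\Gamma\setminus\{1\}}O(\gamma)$ is non-empty, then $\Gamma$ has a ping-pong ideal.
\end{theorem}

\begin{proof}
Let $\lambda$ be the sum of the fundamental weights of the nodes in $\Theta$. Since $\Theta$ is $\Gamma$-invariant, $\Gamma$ acts projectively on $V=V_\lambda$. We shall verify the hypotheses of Theorem \ref{ThmProj} in a submodule of an exterior power of $V$.

\smallskip\noindent\emph{Step 1: an absolute value.}
By \cite[Theorem 3]{Ti72}, $\Gamma\cap G$ has a finitely generated Zariski dense subgroup $\Gamma_1$. Only finitely many roots of unity have bounded degree over a finitely generated field. So, by density, some element of $\Gamma_1$ has two eigenvalues on $V$ whose ratio $\rho$ has infinite order. By \cite[Lemma 4.1]{Ti72}, the field generated by $\rho$ and the entries of $\Gamma_1$ embeds in a local field in which $|\rho|\neq1$. This embedding extends to an abstract isomorphism of $\C$ with $\Omega=\C$ or $\overline{\Q}_p$. We identify the two fields through it. Then $\Gamma_1$ is unbounded in $\PGL(V)$.

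\smallskip\noindent\emph{Step 2: limits of minimal rank.}
Consider all limits in $\PP(\End V)$ of sequences lying in some finitely generated subgroup of $\Gamma$. Let $r$ be their minimal rank; by Step 1, $r<\dim V$. A non-zero product of such limits is again such a limit. So it has rank exactly $r$ as soon as one factor does.

Let $a_m\to A$ be a sequence of this kind with $A$ of rank $r$. As $\Gamma\cap G$ has finite index in $\Gamma$, we may assume that the $a_m$ lie in a finitely generated group $\Gamma_0$ with $\Gamma_1<\Gamma_0<\Gamma\cap G$. We may also assume that $a_m^{-1}$ has a limit $A'$. Choose $x\in\Gamma_0$ with $Ax^{\pm1}A'\neq0$, and put $f_m=a_mxa_m^{-1}$. Then $f_m^{\pm1}\to\pi^\pm=Ax^{\pm1}A'$. Both limits have rank $r$ and image $\im A$. Moreover $\pi^-\pi^+=0$, since this product is scalar and singular.

\smallskip\noindent\emph{Step 3: transversality.}
Write a Cartan decomposition $f_m=k_md_mk_m'$ in the split group $G$ over a local subfield, with $d_m$ dominant for a Borel subalgebra $\bb_0$. Pass to a subsequence along which $k_m\to k$, and $k_m'$ and $d_m^{\pm1}$ converge as well. The eigenvalue of $d_m$ on the highest weight has maximal absolute value, and so has that of $d_m^{-1}$ on the lowest weight. Hence, for $\bb=k\bb_0$, the vector $v_\bb$ lies in $\im\pi^+$ and the form $\varphi_\bb$ vanishes on $\ker\pi^-$.

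Given $\gamma\in\Gamma\setminus\{1\}$, choose $x\in\Gamma_0$ such that $x\bb$ is generic for $\gamma$. Lemma \ref{LemOpp}(3) gives $\varphi_\bb(x^{-1}\gamma xv_\bb)\neq0$. So $\pi^-x^{-1}\gamma x\pi^+$ is non-zero, and thus has rank $r$.

\smallskip\noindent\emph{Step 4: reduction to rank one.}
The maps $\wedge^r\pi^\pm$ have the same image, a line $l$, and they preserve every $\g$-submodule of $\wedge^rV$. Decompose $\wedge^rV$ into irreducible submodules. Both maps vanish on all summands but one, namely the summand $V'$ containing $l$.

For $\gamma\in\Gamma$, choose $x\in\Gamma_0$ with $\pi^+x\gamma\pi^+\neq0$. This product has rank $r$, so $\wedge^r\pi^+$ does not vanish on the irreducible submodule $\gamma V'$. Therefore $l\subset\gamma V'$, and $\gamma V'=V'$.

By Step 3, condition \eqref{EqTransverse} holds on $V'$ for the maps $\wedge^r\pi^\pm$. Since $\pi^-\pi^+=0$, it follows that $\dim V'\geq2$ and that $\Gamma$ embeds in $\PGL(V')$. The group $\Gamma_0$ is Zariski connected and irreducible on $V'$. Theorem \ref{ThmProj} applies.
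\end{proof}

\begin{proof}[Proof of Theorem B]
As before, $(2)$ implies $(1)$ and $(3)$, and $(1)$ implies $(4)$. By Jordan's theorem, ${\rm Alt}(\mathbb N)$ is not linear in characteristic zero, so $(3)$ implies $(4)$. By Theorem D, it remains to show that $\Gamma$ has a ping-pong ideal when it is MIF.

Since $\Gamma$ is countable, we may assume that $\Gamma<{\rm GL}_n(\C)$. Let $\Gamma^0$ be its intersection with the identity component of its Zariski closure. No non-trivial $w\in\Gamma*\langle t\rangle$ takes the value $1$ on all of $\Gamma^0$, for then $w(t^{[\Gamma:\Gamma^0]})$ would be a mixed identity. Using the words $[tat^{-1},b]$, we see that two non-trivial subgroups normalized by $\Gamma^0$ never commute. So $\Gamma^0$ has no non-trivial solvable normal subgroup, and finitely many non-trivial normal subgroups of $\Gamma^0$ have a non-trivial intersection.

Let $\g$ be the Lie algebra of the Zariski closure modulo its radical. The map $\Gamma^0\to G$ has Zariski dense image and solvable kernel, so it is injective. By the intersection property, $\Gamma^0$ acts faithfully on one simple ideal $\g_1$. Let $\Delta<\Gamma$ be the stabilizer of $\g_1$. The kernel of $\Delta\to\Aut(\g_1)$ meets $\Gamma^0$ trivially, so it commutes with $\Gamma^0$ and is trivial. In particular $\Gamma$ embeds in $\Aut(\g)$.

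Theorem \ref{ThmCommon} applies to $\Delta<\Aut(\g_1)$. It gives a node $\alpha$ of $\g_1$ lying in $O(\gamma)$ for all $\gamma\in\Delta\setminus\{1\}$. An element $\gamma\notin\Delta$ fixes no non-zero vector of $\g_1$, so $\alpha\in O(\gamma)$ by Lemma \ref{LemOpp}(1). Theorem \ref{ThmLinear} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary C]
$(1)$. A non-elementary acylindrical action is of general type, and the kernel of the action on its limit set is a finite normal subgroup. The groups considered are MIF \cite[Corollary 5.10]{HO16}, so Theorem A applies.

$(2)$. By minimality the limit set is the whole boundary of the tree, so Theorem A applies. The Baumslag--Solitar groups in question satisfy the hypotheses by \cite{FLMS22}.

$(3)$. By Lemma \ref{LemList}(1), the node $1$ lies in $O(\gamma)$ for every non-trivial $\gamma\in\PGL_n(\C)$. Apply Theorems \ref{ThmLinear} and D.
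\end{proof}

\begin{remark}
The definition of a small length relies on the boundedness of $S$, and Sections 5 and 6 rely on characteristic zero. We make no claim about unbounded Urysohn spaces, or about Theorem B in positive characteristic.
\end{remark}

\end{document}
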